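# The slope of the moduli space of curves is asymptotic to $48\pi^2/(\log g)^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the effective slope and the moving slope of $\overline{\mathcal M}_g$ are both asymptotic to $48\pi^2/(\log g)^2$. The constant comes from a phase transition in hyperbolic geometry, which we also prove. Genus $g$ surfaces with systole at least $(1-\varepsilon)\log g$ have full metric entropy in moduli space. Those with systole at least $(1+\varepsilon)\log g$ are superexponentially rare.

## 1. Introduction

We work over $\mathbb C$. For $g\ge3$, a nonzero effective divisor on $\overline{\mathcal M}_g$ with no boundary component has class $a\lambda-\sum b_i\delta_i$, where $a>0$ and $b_i\geq 0$. Its *slope* is $a/\min b_i$. Define:

- $s_g$, the infimum of these slopes;
- $s_g^{\rm mov}$, the infimum over *moving* divisors, those with a multiple whose linear system has no fixed component;
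- $s_g^0$, the infimum of $a/b_0$.

Thus $s_g^0\le s_g\le s_g^{\rm mov}$. By [BDPP], $s_g$ is also the supremum of $(\delta\cdot B)/(\lambda\cdot B)$ over curves $B$ that move in a family covering $\overline{\mathcal M}_g$. The search for such curves was the stated motivation for Atanasov's work on interpolation [A].

**Previous results.** Harris and Morrison [HM] conjectured that $s_g\ge 6+12/(g+1)$, and Farkas and Popa [FP] disproved this. For a long time all known upper bounds exceeded $6$ and all lower bounds had order $1/g$. An example is Pandharipande's bound $s_g\ge 60/(g+4)$ [P]. Bakker and Grushevsky [BG] recently found the order of magnitude:
$$c/(\log g)^2\le s_g\le C/(\log g)^2 .$$
Their proof gives $C=1536\pi^2+o(1)$, and their theorem does not say whether $s_g(\log g)^2$ converges.

For the moving slope, the best upper bounds I know of are $6+O(1/g)$, due to Farkas and to van der Geer and Kouvidakis; see [CFM, §1.2]. Chen, Farkas and Morrison ask there whether $\liminf s_g=\liminf s_g^{\rm mov}$.

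We determine the exact asymptotics of all three invariants.

**Theorem A.** *As $g\to\infty$,*
$$s_g^0\ \sim\ s_g\ \sim\ s_g^{\rm mov}\ \sim\ \frac{48\pi^2}{(\log g)^2}.$$
*Moreover, $s_g^{\rm mov}\le 48\pi^2/(\log g-8\log\log g)^2$ for all large $g$.*

In particular, the question of Chen, Farkas and Morrison has a positive answer. Also, the supremum of the slopes of moving curves is $(48\pi^2+o(1))/(\log g)^2$. The proof does not exhibit explicit divisors or curves.

Let $\operatorname{sys}X$ be the length of a shortest closed geodesic on a hyperbolic surface $X$. Let $N_g(L)$ be the least number of Teichmüller balls of radius $R_0$ that cover $\{X\in\mathcal M_g:\operatorname{sys}X\ge L\}$. Here $R_0$ is an absolute constant, fixed in §5.1. For fixed $L>0$, one has $N_g(L)\le g^{(2+o(1))g}$ by Fletcher, Kahn and Markovic [FKM].

**Theorem B.**

1. $N_g(\log g-8\log\log g)\ge g^{(2-o(1))g}$.
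2. *For every $\varepsilon>0$ there is $\eta>0$ such that $N_g((1+\varepsilon)\log g)\le g^{(2-\eta)g}$ for all large $g$.*

Cai [Cai] proved that every large genus has a surface with systole at least $\log g-12\log\log g$. Part 1 strengthens this. For $\varepsilon<1/3$, the set in part 2 is nonempty for infinitely many $g$, because of the arithmetic surfaces of Buser and Sarnak [BS].

**Method.** In §3 we show that a modular form of small slope attains its maximal norm only at surfaces of large systole. Like [BG], we deform an embedded annulus. We use the Weil–Petersson metric in place of the Hodge metric, which gives an inequality with the right constant.

The arithmetic surfaces prevent this step alone from proving Theorem A. In §4 we show, by a dimension count of Poincaré–Siegel type, that one form of small slope forces *many* surfaces of large systole. Section 5 is the main new step. It proves that there are few such surfaces, using a random walk and the Kleitman–Winston container lemma.

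Section 6 constructs the divisors. It starts from the iterated restriction to the boundary introduced in [BG]. We add a volume inequality for forgetful maps, which yields moving divisors, and we treat the separating boundary without losing a constant factor.

## 2. Notation and quoted results

The letters $c,C$ denote positive absolute constants that may change from line to line. Subscripts indicate dependence on parameters.

### Divisor classes

On the stack $\overline{\mathcal M}_{g,n}$ put $\psi=\sum\psi_j$ and $\kappa=12\lambda-\delta+\psi$. Let $\delta_0$ be the class of the divisor of irreducible nodal curves. The class $\kappa$ is ample, and $\lambda$ and the $\psi_j$ are nef. We use the standard formulas for gluing and forgetful maps [ACG]. On $\overline{\mathcal M}_g$ set
$$T_g=\sup\{t:\kappa-t\delta\text{ is pseudo-effective}\},\qquad\text{so that}\qquad s_g=\frac{12}{1+T_g}.$$
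The class $\kappa-t\delta$ is big for $0\le t<T_g$. Pandharipande's bound reads
$$T_g\le (g-1)/5\qquad(g\ge2).\tag{1}$$
Define $T_g^0$ by $s_g^0=12/(1+T_g^0)$. Removing boundary components shows that
$$a\kappa-\textstyle\sum b_i\delta_i\text{ effective}\quad\Longrightarrow\quad a\ge0\ \text{ and }\ b_0\le aT_g^0.\tag{2}$$

### Volumes

On a space of dimension $d$, put $\nu(D)=\lim h^0(kD)/k^d=\operatorname{vol}(D)/d!$, the limit being over divisible $k$. This function extends continuously to real classes. It does not decrease when a pseudo-effective class is added.

Let $v_{g,n}=\nu(\kappa)$ on $\overline{\mathcal M}_{g,n}$, and $v_g=v_{g,0}$. The Weil–Petersson volume is $V_{g,n}=(2\pi^2)^{3g-3+n}v_{g,n}$. Mirzakhani [Mi, §3] proved
$$\nu\Big(\kappa+\sum x_j\psi_j\Big)\le v_{g,n}\exp\Big(\pi\sum\sqrt{x_j}\Big)\qquad(x_j\ge0).\tag{3}$$
She also proved that $V_{g-1,n+2}\le V_{g,n}$ for $n\ge2$, that $V_{g-1,2}/V_{g,0}\to1$, and that $\sum_iV_{i,1}V_{g-i,1}=O(V_{g,0}/g)$. By [MZ, Theorem 1.2], $V_{g,0}\sim C(2g-3)!\,(4\pi^2)^{2g-3}/\sqrt g$. Hence, for large $g$ and all $m\geq 1$,
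$$v_{g+1}\ge v_g\ge c^gg^{2g},\qquad v_{g,2m}\le2(2\pi^2)^mv_{g+m},\qquad \delta\cdot\kappa^{3g-4}\le \frac Cg\,\kappa^{3g-3}.\tag{4}$$

Let $\xi:\overline{\mathcal M}_{h-1,n+2}\to\overline{\mathcal M}_{h,n}$ be the gluing map, with $h\ge4$. For $D$ big and $a\ge0$, filtering sections by their order along the boundary gives
$$\nu(D-a\delta_0)\le\int_a^\infty\nu\big(\xi^*(D-x\delta_0)\big)\,dx.\tag{5}$$
See [BG, Lemma 2.3 and Remark 2.4], where this is deduced from [BFJ].

### The Weil–Petersson metric

Let $\rho|dz|^2$ be the metric of curvature $-1$ on $X$. The Weil–Petersson norm of the tangent vector represented by a Beltrami differential $\mu$ is
$$\|\mu\|_{WP}^2=\sup_q\frac{|\int_X\mu q\,dx\,dy|^2}{\int_X|q|^2\rho^{-1}dx\,dy},$$
where $q$ runs over nonzero holomorphic quadratic differentials. By Cauchy–Schwarz, $\|\mu\|^2_{WP}\le4\pi g\|\mu\|_\infty^2$.

By Wolpert's work [W1, W2, W3] (see also [Fr]), $\kappa$ has a continuous Hermitian metric on $\overline{\mathcal M}_g$, smooth on $\mathcal M_g$, with Chern form $\omega_{WP}/2\pi^2$. Explicitly, if $f$ is a section of $k\kappa$ and $w\mapsto X_w$ is a holomorphic disc, then away from the zeros of $f$,
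$$\Delta_w\,\tfrac1k\log\|f(X_w)\|=-\tfrac2\pi\|\partial_wX_w\|^2_{WP}.\tag{6}$$
Here $\Delta_w=4\partial_w\partial_{\bar w}$. If $q_j$ are the plumbing parameters at a stable curve, the corresponding geodesics have lengths $(1+o(1))\,2\pi^2/\log(1/|q_j|)$ [W3].

### The Kleitman–Winston lemma

We use the form given in [Sa, Lemma 1]. Let $\mathcal G$ be a graph on $n$ vertices. Suppose that every set $W$ of at least $n'$ vertices spans at least $\beta\binom{|W|}2$ edges, and that the integer $q$ satisfies $e^{-\beta q}n\le n'$. Then for $p\ge q$, the number of independent sets of size $p$ is at most
$$\binom nq\binom{n'}{p-q}.\tag{7}$$

## 3. A maximum principle

Let $\operatorname{Mod}(X)$ be the largest $M$ such that the annulus $\{0<\operatorname{Im}\zeta<M\}/\mathbb Z$ embeds conformally in $X$ with noncontractible image. It is the reciprocal of the extremal length systole. The maximum is attained, by the Jenkins–Strebel theorem. The function $\operatorname{Mod}$ is continuous, since a $K$-quasiconformal map changes it by a factor of at most $K$.

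There is an absolute constant $C_0$ such that
$$\operatorname{sys}X\le\pi/\operatorname{Mod}(X)\le\operatorname{sys}X+C_0.\tag{8}$$
The first inequality is the Schwarz lemma. For the second, let $\ell=\operatorname{sys}X$. A shortest geodesic has an embedded collar of half-width
$$w=\max\{\ell/4,\ \operatorname{arcsinh}(1/\sinh(\ell/2))\}.$$
The second term comes from the collar lemma. The first holds because two lifts at distance less than $\ell/2$ would give a noncontractible loop of length less than $\ell$. This collar has modulus $(\pi-2\theta)/\ell$, where $\sin\theta=1/\cosh w$. Since $\theta$ is bounded away from $\pi/2$ and $\theta=O(e^{-\ell/4})$, we get (8).

**Proposition 1.** *Let $t>0$, and let $f\ne0$ be a section of $k\kappa$ vanishing to order at least $kt$ along every boundary divisor. Then every point $X_0$ at which $\|f\|$ is maximal satisfies $\operatorname{Mod}(X_0)\le1/(2\sqrt t)$. In particular,*
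$$\operatorname{sys}X_0\ge2\pi\sqrt t-C_0.$$

*Proof.* Put $\varphi=\frac1k\log\|f\|$, and suppose that $\operatorname{Mod}(X_0)>1/(2\sqrt t)$. Choose $M_0<\operatorname{Mod}(X_0)$ and $\beta>1$ with $\beta\pi/(2M_0^2)<2\pi t$. Let $\Phi$ be the $C^1$ function that vanishes on $(0,M_0]$ and satisfies $\Phi''(M)=\beta\pi/M^3$ for $M>M_0$. Then $0\le\Phi'\le\beta\pi/(2M_0^2)$.

Near a boundary point, (8) and the formula for the short geodesics give
$$\varphi\le t\sum\log|q_j|+O(1)\le-(2\pi t-o(1))\operatorname{Mod}.$$
So $\varphi+\Phi\circ\operatorname{Mod}$ tends to $-\infty$ at the boundary, and attains its maximum at some $X\in\mathcal M_g$. Its value at $X_0$ already exceeds $\max\varphi$. Therefore $M:=\operatorname{Mod}(X)>M_0$, and $f(X)\neq0$.

Let $A\subset X$ be an annulus of modulus $M$. Put $\mu=d\bar\zeta/d\zeta$ on $A$ and $\mu=0$ elsewhere. Let $X_w$ be the deformation with Beltrami coefficient $w\mu$. The map $\zeta\mapsto(\zeta+w\bar\zeta)/(1+w)$ shows that
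$$\operatorname{Mod}(X_w)\ge h(w):=M\operatorname{Re}\frac{1-w}{1+w}.$$
Hence $\varphi(X_w)+\Phi(h(w))$ has a local maximum at $w=0$. The function $h$ is harmonic, and $|\nabla h(0)|=2M$.

On $A$, write a holomorphic quadratic differential as $q=\sum a_je^{2\pi ij\zeta}d\zeta^2$. Then $\int\mu q=Ma_0$. By the Schwarz lemma, $\rho\le(\pi/M)^2/\sin^2(\pi\operatorname{Im}\zeta/M)$ on $A$. Therefore
$$\int_X|q|^2\rho^{-1}\ge|a_0|^2M^3/(2\pi^2),$$
and so $\|\mu\|_{WP}^2\le2\pi^2/M$. By (6), at $w=0$,
$$\Delta_w\big(\varphi(X_w)+\Phi(h(w))\big)\ge-\frac{4\pi}M+\frac{\beta\pi}{M^3}\cdot4M^2>0.$$
This is impossible at a local maximum. ∎

The area bound $\operatorname{sys}X\le2\log(4g-2)$ now gives
$$T_g\le(\log g+C)^2/\pi^2.\tag{9}$$

## 4. Small slope forces many surfaces of large systole

**Proposition 2.** *Let $g$ be large, $t>0$ and $0<\theta\le1$. If $(1+\theta)t<T_g$, then*
$$N_g(2\pi\sqrt t-C_0)\ge(c\,\theta^3)^g\,g^{2g}.$$

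*Proof.* We first show the following.

> If a nonzero section $F$ of $k\kappa$ attains its maximal norm within distance $R_0$ of a point $X$ of Teichmüller space, then $\operatorname{mult}_XF\le Cgk$.

Choose a Teichmüller disc $w\mapsto X_w$ centered at $X$ and passing through the maximum at $w=w_0$, where $|w_0|\le r_0:=\tanh R_0$. Put $r_1=(1+r_0)/2$ and
$$\chi(w)=\tfrac1k\log\big(\|F(X_w)\|/\max\|F\|\big)\le0.$$
For $|w|\le r_1$ we have $\|\partial_wX_w\|_{WP}^2\le Cg$. By (6), $\chi+Cg|w|^2$ is subharmonic there. It is at most $Cg$, and it has a logarithmic pole of weight at least $(\operatorname{mult}_XF)/k$ at $0$. The maximum principle gives
$$0=\chi(w_0)\le Cg-\frac{\operatorname{mult}_XF}k\log\frac{r_1}{r_0},$$
which proves the claim.

After increasing $t$ and $\theta$ slightly, we may assume that they are rational. Cover $\{\operatorname{sys}\ge2\pi\sqrt t-C_0\}$ by $N$ balls of radius $R_0$, and lift their centers to Teichmüller space. For large divisible $k$, choose a nonzero section $f$ of $k(\kappa-(1+\theta)t\delta)$.

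For any nonzero $h\in H^0(k\theta\kappa)$, the product $fh$ is a section of $k(1+\theta)(\kappa-t\delta)$. By Proposition 1 and the claim, $fh$ has multiplicity at most $Cgk$ at one of the centers. The same is then true of $h$.

So taking jets of order $\lceil Cgk\rceil$ at the centers is injective on $H^0(k\theta\kappa)$. Put $d=3g-3$ and let $k\to\infty$. We obtain
$$\theta^dv_g\le N\,(Cg)^d/d!\le C^gN.$$
Now apply (4). ∎

## 5. Surfaces of large systole are rare

We prove Theorem B(2). A surface with large systole is determined, up to bounded distortion and $C^g$ choices, by $2g$ gluings of sides of a polygon. Each gluing contributes a factor of about $g$ to the count. We single out a positive proportion of the gluings, and show that the systole condition reduces their contribution to $g^{1-\sigma}$ each.

We may assume $\varepsilon\le1$. Put $\gamma=\varepsilon/10$ and $\sigma=\gamma/100$. We will choose $\tau\ge4$ and then an integer $R$, both depending only on $\varepsilon$. Finally $g$ is taken large.

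Let $k$ be the least even integer with
$$\ell:=k\tau\ge(\tfrac12+2\gamma)\log g.$$
Then $k\le\log g$, and
$$(1+\gamma)(2\ell+8)<(1+\varepsilon)\log g.\tag{10}$$
Every surface $X$ in this section has genus $g$ and $\operatorname{sys}X\ge(1+\varepsilon)\log g$.

### 5.1. Triangulations

Choose a maximal $1$-separated subset of $X$ and a Delaunay triangulation with this vertex set. The triangles have sides in $[1,2]$ and circumradius at most $1$. They therefore lie in a compact family of nondegenerate hyperbolic triangles. In particular, their areas and angles are bounded below, the vertex degrees are bounded, and there are at most $Cg$ triangles.

Any two triangles in this family, with labelled vertices, are related by a uniformly bi-Lipschitz map that has constant speed on each side. Such a map is obtained by coning from a vertex. So the combinatorial type of the oriented triangulation determines $X$ up to an absolute Teichmüller distance. We take $R_0$ larger than this distance. It then suffices to count combinatorial types, as in [FKM].

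By compactness, we can also divide the family into $C_\varepsilon$ classes, called *shapes*, so that these maps are $(1+\gamma)$-bi-Lipschitz between triangles of the same shape.

### 5.2. A sparse graph with many independent cycles

Choose a maximal $R$-separated set of vertices, and call them *roots*. The balls of radius $R/2$ about the roots are embedded and disjoint, so there are at most $Cge^{-R/2}$ roots. Every vertex is within $CR$ edges of a root. Breadth-first search gives a spanning forest $F$ of the $1$-skeleton, of depth at most $CR$, with one root in each component. Extend $F$ to a spanning tree $\Sigma$. This adds fewer edges than there are roots.

Since $X\setminus\Sigma$ is connected, the dual graph has a spanning tree that crosses no edge of $\Sigma$. Gluing the triangles along this dual tree produces a triangulated polygon $P$ with no interior vertices.

Let $\Lambda$ be the set of edges that neither lie in $\Sigma$ nor cross the dual tree. Euler's formula gives $|\Lambda|=2g$. Each edge of $\Sigma\cup\Lambda$ gives two *sides* of $P$. For a side $s$, let $\Delta_s$ be the triangle of $P$ containing it.

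Choose a subset $\Lambda_0\subset\Lambda$ of size
$$r=\lfloor g/(2R^2)\rfloor$$
such that sides belonging to different edges of $\Lambda_0$ are at least $R^2$ steps apart along $\partial P$. A greedy choice works, because each chosen edge excludes at most $4R^2$ edges.

Let $Z$ be the graph consisting of the edges of $\Lambda_0\cup(\Sigma\setminus F)$, together with the paths in $F$ from their endpoints to the roots. Its number of edges satisfies
$$|Z|\le CR\,(r+ge^{-R/2})\le Cg/R.\tag{11}$$
The graph $Z\cap\Sigma$ is a tree containing all endpoints of edges of $\Lambda_0$. Hence:

> $(*)$ Each $e\in\Lambda_0$ lies on a simple cycle in $Z$ that contains no other edge of $\Lambda_0$. Every edge of $\Sigma\setminus Z$ is a bridge of the graph $\Sigma\cup\Lambda_0$.

### 5.3. A random walk that avoids $Z$

Let $A_\tau$ be the area of a hyperbolic disc of radius $\tau$. On $\mathbb H^2$, let $b(x,y)=1/A_\tau$ if $\operatorname{dist}(x,y)\le\tau$, and $b(x,y)=0$ otherwise. Let $b_k$ be the kernel of the $k$-th power of this operator.

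**Lemma 3.** *If $\tau$ is large in terms of $\gamma$, then*
$$b_k(x,y)\le C_\tau e^{-\operatorname{dist}(x,y)},\qquad\int_{\operatorname{dist}(x,y)\le(1-\gamma)\ell}b_k(x,y)\,dy\le e^{-\gamma\ell/4}.$$

*Proof.* The number $A_\tau b_k(x,y)$ is the mass of the ball $B(y,\tau)$ for the probability density $b_{k-1}(x,\cdot)$. This density is invariant under rotations about $x$. The ball has at least $c_\tau e^{\operatorname{dist}(x,y)}$ disjoint rotated copies. This proves the first bound.

The mean of $(\operatorname{Im}z)^{1/2}$ over a circle of radius $a$ is at most $C(1+a)e^{-a/2}$ times its value at the center. By Schur's test, $b$ has norm at most $C\tau e^{-\tau/2}$ on $L^2(\mathbb H^2)$. Hence $\|b_k(x,\cdot)\|_2\le(C\tau e^{-\tau/2})^k$. By Cauchy–Schwarz, the integral is at most $(C\tau e^{-\gamma\tau/2})^k$. For large $\tau$ this is at most $e^{-\gamma k\tau/4}$. ∎

Fix such a $\tau$. For $x,y\in X$, put $K(x,y)=1/A_\tau$ if $x$ and $y$ are joined by a geodesic segment of length at most $\tau$ that misses $Z$. Otherwise put $K(x,y)=0$. This kernel is symmetric.

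Let $u_j=K^j1$. On $X\setminus Z$ we have $1=u_0\ge u_1\ge u_2\ge\dots>0$. Call a side $s$ *good* if the mean of $u_k$ over $\Delta_s$ is at least $g^{-\sigma}$.

**Lemma 4.** *If $R$ is large in terms of $\tau$ and $\sigma$, then for large $g$ at least $r/2$ edges of $\Lambda_0$ have two good sides.*

*Proof.* Jensen's inequality for the probability density $K(x,\cdot)/u_1(x)$ gives
$$-u_1(x)\log u_{j+1}(x)\le-u_1(x)\log u_1(x)-\int K(x,y)\log u_j(y)\,dy.$$
Integrate over $x$, use the symmetry of $K$, and use $-u\log u\le1-u$. By induction on $j$,
$$-\int_Xu_1\log u_k\le k\int_X(1-u_1)\le C_\tau kg/R.$$
The last step uses (11), since $u_1=1$ outside the $\tau$-neighborhood of $Z$.

For a triangle $\Delta$, let $H(\Delta)\ge0$ be minus the logarithm of the mean of $u_k$ over $\Delta$. Any two interior points of one triangle have $K=1/A_\tau$. So $u_1\ge c_\tau$ almost everywhere, and Jensen's inequality gives
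$$\sum_\Delta H(\Delta)\le C_\tau kg/R.\tag{12}$$

Suppose that $\Delta$ and $\Delta'$ share an edge not in $Z$. A disc of fixed radius about the midpoint of this edge lies in $\Delta\cup\Delta'$ and misses $Z$. From any interior point $x$ of $\Delta$, the walk can step into the first half of this disc, then into the second half, and then to any interior point of $\Delta'$. Thus
$$u_k(x)\ge u_{k+3}(x)\ge c_\tau\int_{\Delta'}u_k .$$
It follows that $H(\Delta)\le H(\Delta')+C_\tau$.

The triangles of two consecutive sides of $P$ are joined inside $P$ by a chain of boundedly many triangles around their common vertex. So $H(\Delta_s)\le H(\Delta_{s'})+C_\tau R^2$ for each of the $R^2$ consecutive sides $s'$ starting at $s$.

Average this over $s'$, and sum over the $2r$ sides $s$ of $\Lambda_0$. By the choice of $\Lambda_0$, each $s'$ occurs at most twice, so each triangle occurs at most six times. By (12),
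$$\sum_sH(\Delta_s)\le\frac6{R^2}\sum_\Delta H(\Delta)+C_\tau rR^2\le C_\tau r\Big(\frac{\log g}R+R^2\Big).$$
For $R$ large and then $g$ large, this is at most $\frac r2\,\sigma\log g$. So at most $r/2$ of these sides are not good. ∎

Fix such an $R$. Choose $\Lambda_1\subset\Lambda_0$ consisting of $p=\lceil r/2\rceil$ edges with two good sides. Note that $p\geq g/(5R^2)$.

Let $S$ be the set of the $2p$ sides of $\Lambda_1$. Number the sides of $P$ in cyclic order. Each edge of $\Lambda_1$ gives an ordered pair of sides, with the lower number first. These pairs form a set
$$I(X)\subset S\times S,\qquad |I(X)|=p.$$
We fix all these choices once for each $X$.

### 5.4. Codes

The *code* of $X$ consists of:

- **(a)** the combinatorial triangulated polygon $P$, with its numbered sides and the shapes of its triangles;
- **(b)** for each side, which of the sets $\Sigma\setminus Z$, $\Sigma\cap Z$, $\Lambda\setminus\Lambda_0$, $\Lambda_0\setminus\Lambda_1$, $\Lambda_1$ contains its edge;
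- **(c)** the pairing of the sides coming from $\Lambda\setminus\Lambda_1$;
- **(d)** the pairing of the sides coming from $\Sigma\setminus Z$.

**Lemma 5.** *There are at most $C_\varepsilon^g\,g^{2g-p}$ codes. The code and $I(X)$ together determine the triangulation of $X$ up to $C^g$ possibilities.*

*Proof.* Cut a surface along a connected graph. A boundary walk that traverses a bridge can return only along the other side of that bridge. So the two sides of a bridge lie on the same boundary circle, and the pairs belonging to different bridges do not interlace. Consequently, if we know the cut surface and the $2j$ sides belonging to some set of bridges, their pairing is encoded by words in parentheses. There are at most $4^j$ possibilities.

There are $C_\varepsilon^g$ choices for (a) and (b), by the Catalan bound on triangulated polygons. There are at most $(4g)^{2g-p}$ choices for (c). These data determine the surface cut along $\Sigma\cup\Lambda_0$. By $(*)$ and the previous paragraph, there are at most $C^g$ choices for (d).

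Finally, the code and $I(X)$ determine the surface cut along $\Sigma$. All edges of $\Sigma$ are bridges of $\Sigma$, so at most $C^g$ gluings remain. ∎

### 5.5. Containers

**Lemma 6.** *Among the surfaces with a given code, at most $C_\varepsilon^g\,g^{(1-\sigma)p}$ different sets $I(X)$ occur.*

*Proof.* Fix one surface $X_0$ with this code, and let $Q=K^k$ be the associated operator on $L^2(X_0)$. It is positive semidefinite because $k$ is even, and $\|Q\|\le1$.

Let $Q'$ be the kernel that equals $Q$ on pairs at distance greater than $(1-\gamma)\ell$ in $X_0$, and is zero elsewhere. By (10), balls of radius $\ell$ in $X_0$ are embedded, so $Q\le b_k$ on them. Lemma 3 and Schur's test give, for large $g$,
$$0\le Q'(x,y)\le g^{-1/2-\gamma},\qquad\|Q-Q'\|\le g^{-\gamma/8},\qquad\|Q'\|\le1.\tag{13}$$

For $s,s'\in S$, write $s\approx s'$ if $\int_{\Delta_s\times\Delta_{s'}}Q'>0$. This implies $s\ne s'$. Define a graph $\mathcal G$ on $S\times S$ by joining $(s_1,s_2)$ to $(s_1',s_2')$ when $s_1\approx s_1'$ and $s_2\approx s_2'$.

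*Step 1: $I(X)$ is independent in $\mathcal G$ for every $X$ with the given code.*

Let $Y_0$ and $Y$ be the surfaces obtained by cutting $X_0$ and $X$ along their graphs $Z$. The code determines the cut surface combinatorially, together with the shapes of its triangles. So there is a $(1+\gamma)$-bi-Lipschitz homeomorphism $Y_0\to Y$ that preserves the numbered sides and their midpoints.

If $s\approx s'$, the midpoints of $s$ and $s'$ are joined through the interior of $Y_0$ by a path of length at most $\ell+4$.

Suppose that the pairs belonging to two edges $e\ne e'$ of $\Lambda_1$ in $X$ are adjacent in $\mathcal G$. Transfer the two paths to $Y$. In $X$ they join to form a loop of length at most $(1+\gamma)(2\ell+8)$. This loop crosses $e$ once, crosses $e'$ once, and otherwise misses $Z$. It therefore crosses the cycle through $e$ given by $(*)$ exactly once, so it is not contractible. By (10), this contradicts the bound on $\operatorname{sys}X$.

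*Step 2: every $W\subset S\times S$ with $|W|\ge g^{2-\sigma}$ spans at least $g^{-1+\gamma}|W|^2$ edges.*

On $X_0\times X_0$ put
$$w=\sum_{(s_1,s_2)\in W}\mathbf 1_{\Delta_{s_1}\times\Delta_{s_2}}.$$
A triangle has at most three sides, so $\|w\|_2^2\le C|W|$. All sides in $S$ are good for $X_0$, and $Q1=u_k\le1$. The Cauchy–Schwarz inequality for the positive semidefinite operator $Q\otimes Q$ gives
$$\langle w,(Q\otimes Q)w\rangle\ge\frac{\langle w,u_k\otimes u_k\rangle^2}{\langle1,u_k\otimes u_k\rangle}\ge c\,g^{-2-4\sigma}|W|^2.$$
The right side is at least $cg^{-5\sigma}|W|$. By (13), replacing $Q$ by $Q'$ changes the left side by at most $Cg^{-\gamma/8}|W|$. This error is negligible, since $5\sigma<\gamma/8$.

Let $e(W)$ be the number of edges spanned by $W$. The pointwise bound in (13) now gives
$$c\,g^{-2-4\sigma}|W|^2\le\langle w,(Q'\otimes Q')w\rangle\le Cg^{-1-2\gamma}e(W).$$
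This proves Step 2.

*Step 3: counting.*

The graph $\mathcal G$ has $4p^2\le g^2$ vertices. Apply (7) with $\beta=g^{-1+\gamma}$, $n'=\lceil g^{2-\sigma}\rceil$ and $q=\lceil g^{1-\gamma/2}\rceil$. Since $p\ge g/(5R^2)$, the number of independent sets of size $p$ is at most
$$g^{2q}\Big(\frac{e\,n'}{p-q}\Big)^{p-q}\le C_\varepsilon^g\,g^{(1-\sigma)p}.\qquad∎$$

**Proof of Theorem B(2).** By Lemmas 5 and 6, at most $C_\varepsilon^g\,g^{2g-\sigma p}$ triangulations occur. So we may take $\eta=\sigma/(6R^2)$. ∎

**Corollary 7.** $T_g\le(1+o(1))(\log g)^2/(4\pi^2)$.

*Proof.* Fix $0<\varepsilon\le1$, and define $t$ by $2\pi\sqrt t=(1+\varepsilon)\log g+C_0$. If $T_g>(1+\varepsilon)t$, then Proposition 2 gives $N_g((1+\varepsilon)\log g)\ge(c\varepsilon^3)^gg^{2g}$. For large $g$ this contradicts Theorem B(2). ∎

## 6. Moving divisors of asymptotically minimal slope

### 6.1. Volumes under forgetful maps

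Let $\pi:\overline{\mathcal M}_{g,n+1}\to\overline{\mathcal M}_{g,n}$ be the universal curve, with sections $E_1,\dots,E_n$. Put $d=2g-2+n$. We have
$$\kappa=\pi^*\kappa+\psi_{n+1},\quad\psi_j=\pi^*\psi_j+E_j,\quad\psi_{n+1}E_j=0,\quad\pi_*\psi_{n+1}=d,\quad\pi_*\psi_{n+1}^2=\kappa.$$
For $0<\epsilon\le1$ the class $A_\epsilon=\psi_{n+1}+\epsilon\pi^*\kappa$ is ample.

**Lemma 8.** *Let $L=\pi^*D+x\psi_{n+1}+\sum y_jE_j$ with $x,y_j\ge0$, and let $e=xd+\sum y_j$ be its degree on the fibers. If $L$ is pseudo-effective, so is $D+\frac xd\kappa$. For $g\ge3$,*
$$\nu(L)\le e\cdot\nu\big(D+\tfrac xd\kappa\big).$$

*Proof.* We have
$$\pi_*(A_\epsilon L)=d\,D_\epsilon,\qquad\text{where }D_\epsilon=D+\frac{x+\epsilon e}d\,\kappa.$$
Letting $\epsilon\to0$ proves the first assertion.

For the second, we may assume that all coefficients and $\epsilon$ are rational, and that $L$ is big. Then $D_\epsilon$ is big. Fix a general point $b$ of the base, with regular parameters $z_1,z_2,\dots$, and let $C_b$ be the fiber.

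For large divisible $k$, regard a nonzero $f\in H^0(kL)$ as a section of the vector bundle $\pi_*\mathcal O(kL)$ near $b$. Let $\alpha(f)$ be the lexicographically least exponent in its Taylor series. The corresponding coefficient $f_0$ is a nonzero section of $kL|_{C_b}$. Therefore
$$h^0(kL)\le(ke+1)\,\#\{\alpha(f):f\neq0\}.$$

Given $f$, choose a general $H\in|NA_\epsilon|$, with $N$ large and divisible. It meets $C_b$ transversally in $Nd$ points, at which $f_0\ne0$. The effective divisor $\pi_*(H\cdot\operatorname{div}f)$ has class $Ndk\,D_\epsilon$. Its local equation at $b$ is the product of the restrictions of $f$ to the $Nd$ branches of $H$. So its least exponent is $Nd\,\alpha(f)$.

Thus $\alpha(f)/k$ lies in the Okounkov body of $D_\epsilon$. This is a convex body of Euclidean volume $\nu(D_\epsilon)$, by [LM, Theorem A]. Counting lattice points as $k\to\infty$ gives $\nu(L)\le e\,\nu(D_\epsilon)$. Now let $\epsilon\to0$. ∎

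Apply the lemma to $a\kappa+y\psi-t\delta_0$, with $a,y\geq0$. Forgetting one point replaces $a+y$ by $(a+y)(d+1)/d$, and leaves $y$ and $t$ unchanged. Start with $a=1$ and forget $2m$ points, where $m\le g$. The product telescopes, and every fiber degree is at most $6g(1+y)$. We obtain
$$\nu_{\overline{\mathcal M}_{g,2m}}(\kappa+y\psi-t\delta_0)\le\big(6g(1+y)\big)^{2m}\ \nu_{\overline{\mathcal M}_g}\Big(\Big(1+\frac{(1+y)m}{g-1}\Big)\kappa-t\delta_0\Big).\tag{14}$$

### 6.2. The separating boundary

**Lemma 9.** *Let $g$ be large and $\log g\le u\le(\log g)^2$. Let $D$ be an effective $\mathbb Q$-divisor without boundary components, of class $\kappa-\sum t_i\delta_i$ with $t_0\ge u$. Then there is an effective class $\kappa-\sum t_i'\delta_i$ with $t_i'\ge u-1$ for all $i$. It can be taken to be moving if $D$ is moving.*

*Proof.* All $t_i\ge-1$, because $D$ has no boundary component. We first show by induction that $t_i\ge u$ for $1\le i\le(\log g)^5$.

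Pull $D$ back to $\overline{\mathcal M}_{i,1}$ by attaching a general pointed curve of genus $g-i$. The pullback is effective. Since $t_j\ge u$ for $j<i$, the class $\kappa+t_i\psi-u\delta$ is effective on $\overline{\mathcal M}_{i,1}$.

For $i=1$, taking degrees gives $1+t_1\ge12u$. For $i\ge2$, the class equals $\pi^*(\kappa-u\delta)+(1+t_i)\psi$. Lemma 8 and (1) give
$$u\le T_i\Big(1+\frac{1+t_i}{2i-2}\Big)\le T_i+\frac{1+t_i}{10}.$$
By (9), $T_i\le C(\log\log g)^2\le u/2$. So $t_i\ge5u-1\ge u$, which completes the induction.

For larger $i$ we use the Weierstrass divisor on $\overline{\mathcal M}_{g,1}$. By Cukierman [Cu], its class is
$$\mathcal W=\binom{g+1}2\psi-\lambda-\sum_{i=1}^{g-1}\binom{g-i+1}2\delta_{i:1}.$$
Here the marked point of $\delta_{i:1}$ lies on the component of genus $i$.

The divisor $\mathcal W$ is finite over a general point of any prime divisor of $\overline{\mathcal M}_g$. A general member of $|NA_\epsilon|$ avoids any given finite set. Hence $\pi_*(A_\epsilon\mathcal W)$ is moving.

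Take $\epsilon=1/(6g(g+1))$ and divide by $\binom{g+1}2$. Using $12\lambda=\kappa+\delta$, we get a moving class $B=\kappa-\sum w_i\delta_i$ with $w_0\ge0$ and
$$w_i\ge(2i-1)\binom{g-i+1}2\Big/\binom{g+1}2\ge\frac i4\qquad(1\le i\le g/2).$$

Put $\theta=1/\lceil(\log g)^2\rceil$. Then $t_i+\theta w_i\ge u$ for every $i$, and $u/(1+\theta)\ge u-1$. So $(D+\theta B)/(1+\theta)$ has the required properties. ∎

If $D$ has $t_0\ge\log g$, apply the lemma with $u=\min\{t_0,(\log g)^2\}$. It gives $u\le T_g+1$, and (9) then forces $u=t_0$. So for large $g$,
$$T_g^0\le\max\{\log g,\ T_g+1\}\le\tfrac12(\log g)^2.\tag{15}$$

### 6.3. A class of nearly full volume

For large $g$, define $t$, $m$ and $y$ by
$$2\pi\sqrt t=\log g-7\log\log g,\qquad m=\lfloor g/(\log g)^4\rfloor,\qquad y=(\log g)^2.$$

**Proposition 10.** *There is a rational number $u=t-O(1)$ such that, on $\overline{\mathcal M}_g$,*
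$$\nu(\kappa-u\delta_0)\ge e^{-Cg/(\log g)^2}\,v_g.$$

*Proof.* The gluing map satisfies $\xi^*\kappa=\kappa$ and $\xi^*\psi_j=\psi_j$. The class $\xi^*\delta_0$ is $\delta_0-\psi_{n+1}-\psi_{n+2}$ plus an effective class. Following [BG], we apply (5) $m$ times, starting on $\overline{\mathcal M}_{g+m}$:
$$v_{g+m}\le\int_{0\le x_1\le\dots\le x_m}\nu\Big(\kappa+\sum_{j=1}^mx_j(\psi_{2j-1}+\psi_{2j})-x_m\delta_0\Big)\,dx.$$
The integrand is a volume on $\overline{\mathcal M}_{g,2m}$. We split the integral into three ranges.

*The range $x_m\le t$.* By (3) and (4), it contributes at most
$$v_{g,2m}\,e^{2\pi m\sqrt t}\,\frac{t^m}{m!}\le2v_{g+m}\Big(\frac{2\pi^2e\cdot t\,e^{2\pi\sqrt t}}m\Big)^m\le\tfrac12v_{g+m}.$$
The last step uses $te^{2\pi\sqrt t}\le g/(\log g)^5$.

*The range $x_m>y$.* If the integrand is nonzero, then $\kappa+x_m\psi-x_m\delta_0$ is big. By (14) and (2),
$$x_m\le T_g^0\Big(1+\frac{(1+x_m)m}{g-1}\Big).$$
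By (15) and the choice of $m$, this forces $x_m\le y$. So this range contributes nothing.

*The range $t<x_m\le y$.* It contributes at most $y^m\,\nu(\kappa+y\psi-t\delta_0)$.

Put $a=1+(1+y)m/(g-1)=1+O((\log g)^{-2})$. Combining the three estimates with (14) and (4) gives
$$\nu(a\kappa-t\delta_0)\ge\tfrac12v_{g+m}\,y^{-m}\big(6g(1+y)\big)^{-2m}\ge g^{-3m}v_g.$$
Divide by $a^{3g-3}$, and take $u=\lfloor t/a\rfloor$. ∎

### 6.4. Proofs of Theorem A and Theorem B(1)

Put $d=3g-3$, and let $u$ be as in Proposition 10. For large divisible $k$, write
$$|k(\kappa-u\delta_0)|=|kD|+kE,$$
where $kE$ is the fixed divisor. The class $D$ is moving. By Fujita approximation [La, §11.4], we can choose $k$ so that $\nu(D)\ge\frac12\nu(\kappa-u\delta_0)$.

Write $D=a\kappa-\sum b_i\delta_i$. A general member of $|kD|$ has no boundary component, so $12a\lambda-D$ is effective. The Khovanskii–Teissier inequality for the nef classes $12\lambda=\kappa+\delta$ and $\kappa$, together with (4), gives
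$$\nu(D)\le a^d\,\nu(12\lambda)\le a^dv_g\Big(1+\frac{\delta\cdot\kappa^{d-1}}{\kappa^d}\Big)^d\le Ca^dv_g.$$
Comparing with Proposition 10, we find $a\ge1-O((\log g)^{-2})$.

The class
$$E=(1-a)\kappa-(u-b_0)\delta_0+\sum_{i>0}b_i\delta_i$$
is effective. By (2) and (15), $a\le1$ and $u-b_0\le(1-a)T_g^0=O(1)$. Hence $b_0/a\ge t-O(1)$.

Apply Lemma 9 to $D/a$. It gives a moving class $\kappa-\sum t_i'\delta_i$ with all $t_i'\ge t-O(1)$. Therefore $T_g\ge t-O(1)$, and for large $g$,
$$s_g^{\rm mov}\le\frac{12}{t-O(1)}\le\frac{48\pi^2}{(\log g-8\log\log g)^2}.$$
On the other hand, Corollary 7 and (15) give
$$s_g^0=\frac{12}{1+T_g^0}\ge\frac{48\pi^2-o(1)}{(\log g)^2}.$$
Since $s_g^0\le s_g\le s_g^{\rm mov}$, this proves Theorem A.

Finally, define $t'$ by $2\pi\sqrt{t'}=\log g-8\log\log g+C_0$, and put $\theta=1/\log g$. For large $g$, the bound $T_g\ge t-O(1)$ implies $(1+\theta)t'<T_g$. Proposition 2 then gives
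$$N_g(\log g-8\log\log g)\ge\big(c/(\log g)^3\big)^gg^{2g}=g^{(2-o(1))g}.$$
This proves Theorem B(1). ∎

## References

- [A] A. Atanasov, *Interpolation and vector bundles on curves*, arXiv:1404.4892.
- [ACG] E. Arbarello, M. Cornalba, P. Griffiths, *Geometry of Algebraic Curves II*, Springer, 2011.
- [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
- [BFJ] S. Boucksom, C. Favre, M. Jonsson, *Differentiability of volumes of divisors and a problem of Teissier*, J. Algebraic Geom. 18 (2009).
- [BG] B. Bakker, S. Grushevsky, *The asymptotic slopes of $\overline{\mathcal M}_g$ and $\overline{\mathcal A}_g$*, arXiv:2612.02343.
- [BS] P. Buser, P. Sarnak, *On the period matrix of a Riemann surface of large genus*, Invent. Math. 117 (1994).
- [Cai] Y. Cai, *A note on surfaces with large systoles*, arXiv:2608.26660.
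- [CFM] D. Chen, G. Farkas, I. Morrison, *Effective divisors on moduli spaces*, arXiv:1205.6138.
- [Cu] F. Cukierman, *Families of Weierstrass points*, Duke Math. J. 58 (1989).
- [FKM] A. Fletcher, J. Kahn, V. Markovic, *The moduli space of Riemann surfaces of large genus*, arXiv:1202.5780.
- [FP] G. Farkas, M. Popa, *Effective divisors on $\overline{\mathcal M}_g$ and a counterexample to the slope conjecture*, arXiv:math/0209171.
- [Fr] G. Freixas i Montplet, *An arithmetic Riemann–Roch theorem for pointed stable curves*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
- [HM] J. Harris, I. Morrison, *Slopes of effective divisors on the moduli space of stable curves*, Invent. Math. 99 (1990).
- [La] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.
- [LM] R. Lazarsfeld, M. Mustață, *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
- [Mi] M. Mirzakhani, *Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus*, J. Differential Geom. 94 (2013).
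- [MZ] M. Mirzakhani, P. Zograf, *Towards large genus asymptotics of intersection numbers on moduli spaces of curves*, Geom. Funct. Anal. 25 (2015).
- [P] R. Pandharipande, *Descendent bounds for effective divisors on $\overline M_g$*, arXiv:0805.0601.
- [Sa] W. Samotij, *Counting independent sets in graphs*, arXiv:1412.0940.
- [W1] S. Wolpert, *On obtaining a positive line bundle from the Weil–Petersson class*, Amer. J. Math. 107 (1985).
- [W2] S. Wolpert, *Chern forms and the Riemann tensor for the moduli space of curves*, Invent. Math. 85 (1986).
- [W3] S. Wolpert, *The hyperbolic metric and the geometry of the universal curve*, J. Differential Geom. 31 (1990).
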